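# Non-Annealed but Not Glassy: The Quantum $p$-Spin Model at All Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldwin and Swingle showed that the annealed free energy fails at low temperature in all-to-all disordered models with a tensor product Hilbert space, and left the nature of the low-temperature phase open. We prove that the quantum $p$-spin model, with $p$ a sufficiently large constant, has no spin glass order at any temperature, including zero. The result follows from an inequality valid for every state: a magnetization $m$, in any pattern, costs a free energy of at least $[(1-\eta)m]^p$ per spin, where $\eta\to0$ as $p\to\infty$. We also show that the quenched and annealed free energies agree up to $\beta=(3-o(1))^p$, and that the base 3 is sharp. Finally, the ground-state response to a field $h$ scales as $h^{p/(p-1)}$, as for an operator with the SYK dimension $1/p$. The proofs do not use the replica trick.

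## I. Introduction

The Sachdev-Ye-Kitaev (SYK) model [1,2] has random all-to-all couplings, yet it remains a critical liquid as it is cooled. Its quenched and annealed free energies agree at every temperature [3], and both are now known to be given by the Schwinger-Dyson equations [4]. It is natural to ask whether such a liquid can be made from qubits.

Baldwin and Swingle [5] found an obstruction. With a tensor product Hilbert space, the annealed free energy diverges as $T\to0$ and must separate from the quenched one. They inferred that the replica overlap matrix cannot remain diagonal, and asked whether replica symmetry is broken.

Later work pointed to a different answer for the quantum $p$-spin model. Swingle and Winer [6] observed that the quenched free energy can be governed by a diagonal saddle other than the annealed one. From exact diagonalization they conjectured that the model is a non-glassy, SYK-like liquid for $p\ge5$; see also Ref. [7]. Zlokapa, Kiani and Anschuetz [8] used the replica trick to find a glass at $p=3$, and no glass at large $p$ in the range $\beta=e^{o(p)}$. That range ends before the annealed approximation fails.

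The rigorous results of which we are aware do not decide the question. Ref. [3] bounds the difference between the quenched and annealed pressures by $O(\beta^23^{-p})$, and Ref. [9] bounds the ground-state energy. Absence of order at all temperatures is known for the Sherrington-Kirkpatrick model in a strong transverse field [10], but here there is no field to polarize the spins.

We prove the absence of glassiness conjectured in Refs. [6,8] for all large fixed $p$. The theorem covers every temperature, including those at which the annealed free energy is wrong.

Sec. II defines the models. Sec. III states the results and reduces them to two propositions about a single spin in a bath. Sec. IV analyzes that spin, and the Appendix derives the single-spin equations from the $N$-body model.

## II. Models and definitions

Throughout, $p$ is fixed as $N\to\infty$, and $p'=p/(p-1)$. "W.h.p." means with probability tending to 1. Constants $c,C$ are absolute unless they carry a parameter as a subscript.

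- **Quantum $p$-spin model.** Let $\sigma_I$ run over the $\mathcal N=3^p\binom Np$ Pauli strings of weight $p$ on $N$ qubits, and let $g_I$ be independent standard Gaussians. Up to the unit of energy, the model of Ref. [5] is
$$H=\sqrt{N/\mathcal N}\,\sum_I g_I\sigma_I. \tag{1}$$

- **Diluted model.** $H_d$ is a sum of $\mathrm{Poisson}(dN)$ terms $\pm d^{-1/2}\sigma_I$, with independent uniform signs and strings. Let $H_0$ be Hermitian and independent of the couplings. It may also act on an auxiliary space of dimension $e^{O(N)}$. Then, uniformly in $H_0$,
$$N^{-1}\mathbb E\big[\lambda_{\min}(H_0+H_d)-\lambda_{\min}(H_0+H)\big]\to0 \tag{2}$$
as $N\to\infty$ and then $d\to\infty$. This is Lindeberg's replacement argument (cf. [11]). The couplings have the same first two moments in both models, and third derivatives of $\ln Z$ are $O(\beta^3)$. Hence $\mathbb E\ln Z$ changes by $O(\beta^3N/\sqrt d)+o(N)$, and we may take $\beta$ large.

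- **Single-spin model.** Let $\mu$ be a finite measure on $(0,\infty)$ such that $b(\Lambda)=\int_{(0,\Lambda]}d\mu/\omega$ is bounded. A spin couples to a static field $B\in\mathbb R^3$ and to three bosonic baths:
$$K=K_0+\sigma\cdot(\phi+B),\qquad \phi^\alpha=a^\alpha(1)+a^\alpha(1)^\dagger. \tag{3}$$
Here $[a^\alpha(f),a^{\alpha'}(f')^\dagger]=\delta_{\alpha\alpha'}\int\bar ff'\,d\mu$. The operator $K_0\ge0$ commutes with $\sigma$ and evolves the modes freely. We require $K\ge0$ and a ground vector $\Omega$ with $K\Omega=0$. The modes above any positive frequency form a Fock tensor factor, but we do not assume this of all modes together. The field $\phi$ is defined by removing an infrared cutoff, which is possible because $\|a(1_J)\xi\|^2\le\langle\xi,K_0\xi\rangle\int_Jd\mu/\omega$ for any band $J$.

For the $N$-body model and a state $\rho$, let $m_i=\mathrm{Tr}\,\rho\sigma_i\in\mathbb R^3$. We use normalized norms $\|m\|_\ell^\ell=N^{-1}\sum_i|m_i|^\ell$ and the product $u\cdot m=N^{-1}\sum_iu_i\cdot m_i$.

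Let $R_k(\rho)$ be the average of $(\mathrm{Tr}\,\rho\sigma_I)^2$ over strings of weight $k$. Up to $O(1/N)$, it is the $k$th moment in $\rho\otimes\rho$ of the overlap
$$Q=\frac1{3N}\sum_{i,\alpha}\sigma_i^\alpha\otimes\sigma_i^\alpha.$$
In particular, $R_1$ is the Edwards-Anderson parameter.

The free energy of a state is $f_\beta(\rho)=[\mathrm{Tr}\,\rho H-S(\rho)/\beta]/N$, and its excess is $\delta_\beta(\rho)=f_\beta(\rho)-\min f_\beta$. We allow $\beta=\infty$. Finally, $Ne(u)$ is the ground energy of $H+\sum_iu_i\cdot\sigma_i$.

For the single-spin model, let $m=\langle\sigma\rangle$ and $w_B=-B\cdot m$. We have $w_B\ge0$: rotate the spin and the modes above frequency $\lambda$ by $\pi$ about an axis normal to $B$, use $K\ge0$, and let $\lambda\to0$. Let $\nu_B$ be the spectral measure of $K$ in $\sigma^\alpha\Omega$, averaged over $\alpha$.

A *self-consistent solution* is a random single-spin model, with $\mu$ deterministic, such that $\nu=\mathbb E\,\nu_B$ satisfies
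$$\mu=\tfrac p3\,\nu^{*(p-1)}\quad\text{on }(0,\infty). \tag{4}$$
We write $q=\nu(\{0\})$ and $X=\int_{(0,\infty)}d\nu/\omega$. Eq. (4) is the usual mean-field condition [1,5,6,12]. We allow any distribution of $B$, so no ansatz is made about replica symmetry.

## III. Absence of glassiness at large $p$

For every $\eta\in(0,1)$ there is a $p_0$ such that the following hold for all $p\ge p_0$.

**Theorem 1.** *Fix any $\beta\in(0,\infty]$. W.h.p., all states $\rho$ satisfy*
$$\delta_\beta(\rho)\ge(1-\eta)^p\big[3^kR_k(\rho)\big]^{p/2k}-o(1),\qquad 1\le k\le p. \tag{5}$$
*At $\beta=\infty$ they also satisfy $\delta_\infty(\rho)\ge(1-\eta)^p\|m\|_p^p-o(1)$. The errors are uniform in $\rho$.*

The Gibbs state has $\delta_\beta=0$, so $R_1,R_2\to0$ and the overlap distribution is a point mass at zero. The same holds for any state with $\delta_\beta=o(1)$, such as a ground state selected by infinitesimal pinning fields.

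**Theorem 2.** *The difference $N^{-1}(\ln\mathbb EZ-\mathbb E\ln Z)$ tends to zero for $\beta\le[3(1-\eta)]^p$. It stays bounded away from zero for $\beta\ge3^{p+1}$.*

**Theorem 3.** *For $0<h\le1$,*
$$c\,h^{p'}-o(1)\le\mathbb E\max_{\|u\|_2\le h}\big[e(0)-e(u)\big]\le2h^{p'}+o(1).$$

Thus the exponent $p$ in Theorem 1 is optimal.

### A. Warm-up

This paragraph is a guide to the argument and is not used in it. The energy per spin of a fixed state has variance $R_p/N$. For a state with magnetization $m$ and weak correlations, $R_p=(m^2/3)^p$. Choosing the best of $e^{O(N)}$ patterns therefore gains only $O(3^{-p/2}m^p)$. Against this stands the cost of magnetizing a typical pattern. A spin dressed by all fluctuations faster than $\Lambda$ is still a qubit, with a reduced moment $z\approx\Lambda^{1/p}$. Polarizing it costs about $\Lambda\approx m^p$. The cost exceeds the gain by a factor $3^{p/2}$ at every scale.

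### B. From typical fields to arbitrary states

Call a state *factorized* if $R_p\le3^{-p}\|m\|_2^{2p}+o(1)$.

**Lemma 1.** *Let $\ell\ge2$ and $a>0$. Suppose that w.h.p. all factorized states satisfy $\delta_\beta\ge a\|m\|_\ell^p-a'-o(1)$. Then w.h.p. all states satisfy this bound, and also the bound with $\|m\|_\ell^p$ replaced by $(3^kR_k)^{p/2k}$, for $k\le p$. Moreover, all states have $R_p\le3^{-p}+o(1)$.*

*Proof.* We use the pinning lemma [13], as applied to quantum states in Ref. [14]. For any distribution of $N$ variables in a finite alphabet and any $\varepsilon>0$, there is a set of $O_{\varepsilon,p}(1)$ variables with the following property. After conditioning on them, the law of $p$ random variables is within $\varepsilon$ of a product, in mean total variation.

Apply this to the outcomes of measuring each qubit in a random Pauli basis, with $\varepsilon\to0$ slowly. Measure only the chosen qubits, then reset them to the maximally mixed state. With probability $1-o(1)$, the conditional state $\rho_s$ has $R_k=3^{-k}\|m\|_2^{2k}+o(1)$ for all $k\le p$.

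The mean entropy falls by $o(N)$. So does any change in the energy, because the terms touching any bounded set of sites have norm $O(\sqrt N)$ w.h.p. [15]. Hence $\mathbb E_s\delta_\beta(\rho_s)\le\delta_\beta(\rho)+o(1)$. The claims follow from the convexity of $\|m\|_\ell$ and $\sqrt{R_k}$. ∎

**Lemma 2.** *Fix $\beta\le\infty$, $h>0$, $\kappa\in(0,1)$ and conjugate exponents $\ell,\ell'$. Suppose that adding any deterministic field with $\|u\|_{\ell'}\le h$ lowers $\mathbb E\min f_\beta$ by at most $\psi+o(1)$. Then w.h.p. all states satisfy*
$$\delta_\beta\ge(1-\kappa)h\|m\|_\ell-\psi-C_\kappa\sqrt{R_p}-o(1). \tag{6}$$

*Proof.* The ball of radius $h$ has a $\kappa h$-net with at most $(3/\kappa)^{3N}$ points. For $u$ in the net and $r\in\{1/N,2/N,\dots,1\}$, set
$$Y_{u,r}=\min\{f_\beta(\rho)+u\cdot m:\ R_p(\rho)\le r^2\}.$$
Its mean is at least $\mathbb E\min f_\beta-\psi-o(1)$, and it is $(r/\sqrt N)$-Lipschitz in $g$. It therefore falls more than $C_\kappa r$ below its mean with probability at most $e^{-NC_\kappa^2/2}$. Take $C_\kappa^2=6\ln(3/\kappa)+2$ and a union bound. For each state, some net point has $u\cdot m\le-(1-\kappa)h\|m\|_\ell$. Since $\min f_\beta$ concentrates, Eq. (6) follows. ∎

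We shall let $h$ depend on the state. This is justified by applying Lemma 2 on a finite grid of values of $h$, whose mesh tends to zero after $N\to\infty$.

### C. Zero temperature

We need two propositions. The first is proved in the Appendix and the second in Sec. IV.

**Proposition 3 (cavity equations).** *Let $\|u\|_{p'}\le h$ and $s>0$, and put $v_i=u_i+s\zeta_i$ with independent standard Gaussian vectors $\zeta_i$. Let $\rho$ be the Gibbs state of $H_d+\sum_iv_i\cdot\sigma_i$ plus a suitable perturbation of norm $o(N)$. Take $N\to\infty$, then $d\to\infty$, then $\beta\to\infty$, along subsequences, and put $\mathcal E=\lim\mathbb E[-v\cdot m(\rho)]$. There is a self-consistent solution with*
$$3q=\lim\mathbb E\|m(\rho)\|_2^2,\qquad 2X\le\sqrt q/s, \tag{7}$$
$$\mathcal E\le(h+2s)\big(\mathbb E|m|^p\big)^{1/p},\qquad \mathbb Ew_B\le\mathcal E+2p^2q^{p-1/2}/s. \tag{8}$$

**Proposition 4 (single spin).** *Given $\eta>0$, let $p$ be large. Every self-consistent solution with $\mathbb Ew_B\le w$, where $w>0$, satisfies*
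$$\big(\mathbb E|m|^p\big)^{1/p}\le(1+\eta)\max\big(\sqrt q,\,w^{1/p}\big). \tag{9}$$
*If $w\le5$, it also satisfies*
$$c\,w^{2/p}\le q+CwX. \tag{10}$$

Fix $\eta\le1/90$ and put $\theta=1-9\eta\ge0.9$. Define $x\in[0,1]$ by
$$\theta^px^p=\limsup_{N\to\infty}\mathbb E\sup_\rho\big[\theta^p\|m\|_p^p-\delta_\infty(\rho)\big]. \tag{11}$$
We show that $x=0$.

The same value of $x$ results if $H$ is replaced by $H_d$ and $d\to\infty$. To see this, write
$$\|m\|_p^p=\max_{|u_i|\le1}\big[p\,u\cdot m-(p-1)\|u\|_{p'}^{p'}\big],$$
discretize $u$, and treat it as an auxiliary variable in Eq. (2).

*Response to a typical field.* Let $y>0$ with $y\ge2x/3$. Set $h=y^{p-1}$ and $s=\eta h$. Apply Proposition 3 to any sequence of fields with $\|u\|_{p'}\le h$.

The ground energy is concave in the field, and the disorder is invariant under conjugation by local Paulis. Hence $\mathbb Ee(v)\le\mathbb Ee(u)\le\mathbb Ee(0)$. In the limit, $\rho$ attains the energy $e(v)$. Therefore
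$$\mathbb E\delta_\infty(\rho)\le\mathcal E+o(1),\qquad\mathbb E[e(0)-e(u)]\le\mathcal E+o(1). \tag{12}$$

Let $a^p=\lim\mathbb E\|m(\rho)\|_p^p$. Eqs. (11) and (12), with Hölder's inequality, give
$$\theta^p(a^p-x^p)\le\mathcal E\le2y^{p-1}a.$$
Since $x\le1.5y$, this forces $a\le1.6y$ for large $p$. It follows that $\mathcal E\le4y^p$ and, by Eq. (7), that $\sqrt q\le0.93y$.

The last inequality in Eq. (8) now gives $\mathbb Ew_B\le5y^p$. By Eq. (9), $(\mathbb E|m|^p)^{1/p}\le(1+2\eta)y$. Inserting this in Eq. (8) and using Eqs. (2) and (12), we obtain for the model (1)
$$\mathbb E[e(0)-e(u)]\le(1+5\eta)y^p+o(1). \tag{13}$$
This is uniform in $u$, since the sequence of fields was arbitrary.

*Closing the argument.* Suppose that $x>0$. Consider a factorized state with $t=\|m\|_p\ge3x/4$, and choose $y=(1-8\eta)t\ge2x/3$. Lemma 2 with $\kappa=\eta$ and $\ell=p$ gives, for large $p$,
$$\delta_\infty\ge\big[2\eta(1-8\eta)^{p-1}-C_\eta3^{-p/2}\big]t^p-o(1)\ge\theta^pt^p-o(1).$$
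Thus $\delta_\infty\ge\theta^p[\|m\|_p^p-(3x/4)^p]-o(1)$ for all factorized states. By Lemma 1 the same holds for all states. Eq. (11) then gives $x\le3x/4$, a contradiction.

Hence $x=0$. The supremum in Eq. (11) is nonnegative, so it vanishes in probability. With Lemma 1, and after renaming $\eta$, this proves Theorem 1 at $\beta=\infty$. By duality, w.h.p. all fields satisfy
$$e(0)-e(u)\le\big(\|u\|_{p'}/\theta\big)^{p'}+o(1). \tag{14}$$

### D. Positive temperature

Fix $\beta<\infty$. Put $z=\beta^{-1/p}$ and $Z(y)=\mathrm{Tr}\exp(-\beta H+\sum_iy_i\cdot\sigma_i)$.

The entropy per spin is at most $\ln2$, and $p'\le4/3$. Eq. (14) therefore gives $\ln[Z(y)/Z(0)]\le2N$ when $z\|y\|_{4/3}=1$. By convexity, w.h.p.,
$$\ln\frac{Z(y)}{Z(0)}\le2Nz\|y\|_{4/3}\qquad\text{whenever }z\|y\|_{4/3}\le1. \tag{15}$$

This bound is linear in $y$. We improve it by trading weak fields on all sites for stronger fields on a few.

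Stahl's theorem [16] states that, for Hermitian $A$ and $A'$, the function $t\mapsto\mathrm{Tr}\,e^{A+tA'}$ is the Laplace transform of a positive measure. Also, $\cosh(t\lambda)-1\le(t/a)^2[\cosh(a\lambda)-1]$ for $0\le t\le a$. So the average of $Z$ can only increase under the following replacement at any site with $|y_i|\le a$. In place of the field $\pm y_i$ with a random sign, use $\pm ay_i/|y_i|$ with probability $|y_i|^2/a^2$, and zero otherwise.

Let $z\|y\|_2\le t\le1/8$. Give every $y_i$ a random sign, and make the replacement at all eligible sites with $a=t^{1/3}/z$. Let $\varphi$ be the fraction of sites that receive a field of size $a$. Then $\mathbb E\varphi\le t^{4/3}$, so $\mathbb Ee^{N\varphi}\le e^{2Nt^{4/3}}$. The new field $\tilde y$ satisfies
$$z\|\tilde y\|_{4/3}\le t^{1/3}\varphi^{3/4}+t^{4/3}\le1,$$
where the second term accounts for the sites with $|y_i|>a$.

Young's inequality gives $2t^{1/3}\varphi^{3/4}\le\varphi+4t^{4/3}$. By Eq. (15), the sign average of $Z(\pm y)/Z(0)$ is thus at most $e^{8Nt^{4/3}}$. The law of $H$ is invariant under single-site rotations, so Jensen's inequality yields
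$$\mathbb E\ln\frac{Z(y)}{Z(0)}\le8Nt^{4/3}+o(N). \tag{16}$$

Now take a factorized state and put $\vartheta=\|m\|_2/z$, so that $\vartheta^p=\beta\|m\|_2^p$.

If $\vartheta\le\theta^{-2}$, use Lemma 2 with $\ell=2$, $\kappa=1/2$ and $t=(\vartheta/32)^3$. For large $p$ it gives
$$\beta\delta_\beta\ge c\vartheta^4-C3^{-p/2}\vartheta^p-o(1)\ge\theta^{3p}\vartheta^p-o(1),$$
since $\vartheta^4\ge\theta^{2p}\vartheta^p$ and $\theta^2>3^{-1/2}$.

If $\vartheta>\theta^{-2}$, the zero-temperature bound gives
$$\beta\delta_\beta\ge\theta^p\vartheta^p-\ln2-o(1)\ge\tfrac12\theta^p\vartheta^p-o(1).$$

In both cases $\delta_\beta\ge\theta^{3p}\|m\|_2^p-o(1)$. No condition on $p$ involved $\beta$. Lemma 1 completes the proof of Theorem 1. ∎

### E. Where the annealed approximation breaks down

For the second half of Theorem 2 we use the argument of Ref. [5]. Jensen's inequality in the $\sigma^z$ basis gives $N^{-1}\ln\mathbb EZ\ge\ln2+\beta^23^{-p}/2$. Since $-\mathbb Ee(0)\le\sqrt{2\ln2}$ [15], we also have $N^{-1}\mathbb E\ln Z\le\ln2+\beta\sqrt{2\ln2}$. These bounds are separated when $\beta\ge3^{p+1}$.

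For the first half, put $A=(1-\eta)^p3^{p/2}$. Let $\mathcal G$ be the set of couplings for which Eq. (5) holds and $\ln Z\le\mathbb E\ln Z+o(N)$. It has probability at least $1/2$.

Suppose that $g$ is at distance $\lambda\sqrt N$ from $\mathcal G$. Moving the couplings this far changes $f_\beta(\rho)$ by at most $\lambda\sqrt{R_p}$. Eq. (5) says that $\delta_\beta\ge A\sqrt{R_p}-o(1)$ on $\mathcal G$. Using $R_p\le3^{-p}+o(1)$, we get
$$\ln Z(g)\le\mathbb E\ln Z+N\big(\beta3^{-p/2}+o(1)\big)(\lambda-A)_++o(N).$$

If $\beta\le[3(1-\eta)]^p$, the coefficient of $N(\lambda-A)_+$ is at most $2A$. By Gaussian isoperimetry, the distance exceeds $\lambda\sqrt N$ with probability at most $e^{-N\lambda^2/2}$. Since $2A(\lambda-A)\le\lambda^2/2$, integration gives $\ln\mathbb EZ\le\mathbb E\ln Z+o(N)$. The reverse inequality is Jensen's. ∎

### F. The response exponent

The upper bound in Theorem 3 is Eq. (14). For the lower bound, repeat the construction of Sec. III C with $\eta=1/90$, $u=0$ and $y\le1$, starting from any subsequence of $N$.

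Eqs. (7) and (10), with $w=5y^p$, give $cy^2\le q+Cy\sqrt q$. Hence $q\ge cy^2$. We also know that $\mathbb E\|m\|_2^4\le(1.6y)^4+o(1)$. Hölder's inequality then gives $\mathbb E\|m\|_2\ge c_1y-o(1)$ for an absolute $c_1\le1$. The same state has $\mathbb E\delta_\infty\le4y^p+o(1)$.

The quantity in Theorem 3 equals $\mathbb E\sup_\rho[h\|m\|_2-\delta_\infty]$. For $h=5y^{p-1}/c_1$, it is therefore at least $y^p-o(1)$. Eq. (2) transfers this from $H_d$ to $H$, as for Eq. (11). ∎

## IV. Single-spin analysis

Here we prove Proposition 4. Perturbation theory predicts a stable weak-coupling fixed point for a spin in an isotropic, slightly sub-Ohmic bath [17]. We cannot assume such a bath, because $\mu$ is unknown. Instead we show that self-consistency keeps the coupling weak at every scale above $w$.

Write $M(\lambda)=\nu([0,\lambda])$ and $M_B(\lambda)=\nu_B([0,\lambda])$.

### A. An infrared bound

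The first estimate is in the spirit of Gaussian domination [18]. Fix a spin component and a band $J=(\lambda,\Lambda]$. Put
$$b_J=\int_J\frac{d\mu}\omega,\qquad\phi_J=a(1_J)+\text{h.c.},\qquad\pi=ia(1_J/\omega)+\text{h.c.}$$
Then $i[K,\pi]=\phi_J+2b_J\sigma$. Double commutators give
$$\langle\pi\Omega,K\pi\Omega\rangle=b_J,\qquad\langle\phi_J\Omega,K\phi_J\Omega\rangle=\int_J\omega\,d\mu\le\Lambda^2b_J.$$
Apply $\sqrt K/(K+\Lambda)$ to the identity $2b_J\sigma\Omega=iK\pi\Omega-\phi_J\Omega$. Each term on the right then has norm at most $\sqrt{b_J}$. Letting $\lambda\to0$ and averaging, we find
$$b(\Lambda)\int\frac{\omega\,d\nu}{(\omega+\Lambda)^2}\le1. \tag{17}$$

Let $\tilde\nu$ be the law of the largest of $p-1$ samples from $\nu$, and put $\tilde b(\Lambda)=\int_{(0,\Lambda]}d\tilde\nu/\omega$. The sum of the samples lies between their maximum and $p$ times it. Eq. (4) therefore gives $b(\Lambda)\le p\,\tilde b(\Lambda)$ and $b(p\Lambda)\ge\tilde b(\Lambda)/3$. Also, $d\tilde\nu\le pM(\Lambda)^{p-2}d\nu$ on $(0,\Lambda]$.

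Let $\Lambda_1$ be a median of the measure $d\tilde\nu/\omega$ on $(0,\Lambda]$. Apply Eq. (17) at $p\Lambda_1$, keeping only $\omega\in[\Lambda_1,\Lambda]$:
$$1\ge\frac{\tilde b(\Lambda)}6\cdot\frac{\tilde b(\Lambda)}{2p(p+1)^2M(\Lambda)^{p-2}}.$$
Thus
$$b(\Lambda)^2\le12p^3(p+1)^2M(\Lambda)^{p-2}. \tag{18}$$

### B. Fast modes

We add the modes one frequency shell at a time, following the method of Refs. [19,20]. The scales are $\Lambda\in r^{\mathbb Z}$, where $r$ is a small absolute constant. A second small constant $\gamma$ is chosen depending on $\eta$, and $p$ is chosen last.

Let $H_\Lambda$ be the Hamiltonian of the spin and the modes above $\Lambda$, without $B$, shifted to have ground energy zero. Put $W=1+H_\Lambda/\Lambda$. Call $\Lambda$ *regular* if three conditions hold:

1. The ground space is a spin-1/2 doublet, with projector $P$, and the gap is at least $\Lambda/2$.
2. $P\sigma P=z\tilde\sigma$ with $z=z(\Lambda)>0$. Here $\tilde\sigma$ denotes the Pauli operators of the doublet, extended by zero.
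3. Each component satisfies
$$\|W^{-1/4}\sigma W^{-1/4}\|\le2z,\qquad\|W^{-1/4}P^\perp\sigma P\|\le C_0\gamma z. \tag{19}$$

**Lemma 5.** *There are absolute $r$ and $C_0$ such that the following holds for small $\gamma$. All large scales are regular, with $z=1+O(\sqrt p/\Lambda)$. If $\Lambda$ is regular and $\varepsilon=z\sqrt{\mu((r\Lambda,\Lambda])}/\Lambda\le\gamma$, then $r\Lambda$ is regular and $z(r\Lambda)=(1+O(\varepsilon))z(\Lambda)$.*

*Proof.* Let $H_0$ be $H_\Lambda$ plus the free Hamiltonian $H_{\rm sh}$ of the shell. Its gap is at least $r\Lambda$. Let $P_0$ be its ground projector, and put $W_0=1+H_0/(r\Lambda)$ and $n=1+H_{\rm sh}/(r\Lambda)$.

The field of the shell obeys $\phi_{\rm sh}^2\le4\mu((r\Lambda,\Lambda])\,n$. The square root is operator monotone, and $W^{1/2}n^{1/2}\le W_0$. Eq. (19) therefore gives
$$\pm\sigma\cdot\phi_{\rm sh}\le12\varepsilon'\,r\Lambda\,W_0,\qquad\varepsilon'=\varepsilon/r.$$

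Perturbation theory for forms yields a doublet $P'$ with gap at least $r\Lambda/2$. Rotational symmetry keeps it degenerate. The new weight satisfies $W'=(1+O(\varepsilon'))W_0$ as a form, and the same holds for the square roots. There is a rotation-covariant isometry $U$ from the old doublet onto the new one, with $\|W_0^{1/2}(U-P_0)\|=O(\varepsilon')$. In particular, $z'=(1+O(\varepsilon'))z$. These implied constants do not depend on $r$ or $C_0$.

On the range of $P^\perp$ we have $W\le3rW_0$. The remainder $\sigma'=\sigma-z\tilde\sigma$ thus satisfies
$$\|W_0^{-1/4}\sigma'W_0^{-1/4}\|\le6(3r)^{1/4}z,\qquad\|W_0^{-1/4}\sigma'P_0\|\le(3r)^{1/4}C_0\gamma z.$$
Choose $r$ with $6(3r)^{1/4}\le1/2$. The first estimate restores the first bound in Eq. (19).

Next, $\sigma U=zU\tilde\sigma+\sigma'P_0+O(\varepsilon'z)$ in the norm $\|W_0^{-1/4}\,\cdot\,\|$. The first term lies in the range of $P'$. The second bound in Eq. (19) is therefore restored when $C_0$ is a large multiple of $1/r$.

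For a large scale, apply the same step to the bare spin, with all higher modes as one shell. Their total weight is at most $p/3$. ∎

### C. Slow modes

Call a regular scale *weak* if $z^2b(\Lambda)\le\gamma^2\Lambda$. All large scales are weak, and a weak scale has $\varepsilon\le\gamma$. Call $\Lambda\ge\gamma^{-4}w$ *accessible* if all larger scales are weak. By Lemma 5, an accessible scale is regular and satisfies
$$z^2b(\Lambda)\le C\gamma^2\Lambda,\qquad\Big|\ln\frac{z(\Lambda')}{z(\Lambda)}\Big|\le\frac14\ln\frac{\Lambda'}\Lambda\quad(\Lambda'\ge\Lambda). \tag{20}$$

**Lemma 6.** *Let $\Lambda$ be accessible, and suppose that $w_B\le\gamma\Lambda$. Then:*

*(a) $|m|\le(1+\gamma)z$ and $M_B(\Lambda)\le Cz^2$.*

*(b) $\int(1+\gamma^2\omega/\Lambda)^{-1}d\nu_B\ge(1-C\gamma^3)z^2$.*

*(c) If $\Lambda$ is not weak, then $M_B(\gamma^3\Lambda)\le(1-c\gamma^2)z^2$.*

Part (c) says that slow modes of appreciable strength make the dressed spin relax.

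*Proof.* Split off the fast modes:
$$K=H_\Lambda+T+\sigma\cdot\Phi-E,\qquad\Phi=B+\phi_{(0,\Lambda]}.$$
Here $T$ acts on the remaining tensor factor, and its spectrum begins at zero. Put $W_s=1+T/\Lambda$.

Since $K\ge0$, trial states bound $E$ from above. Polarizing the doublet against $B$ gives $E\le-z|B|$. Polarizing it in either direction along an axis and displacing the slow modes coherently gives $E\le-z^2b(\Lambda)$.

By Eq. (20), $\|\phi_{(0,\Lambda]}W_s^{-1/2}\|\le3\sqrt{\Lambda b(\Lambda)}\le C\gamma\Lambda/z$. With Eq. (19), this gives
$$\pm\sigma\cdot\phi_{(0,\Lambda]}\le C\gamma(\Lambda+H_\Lambda+T).$$
From $\langle K\rangle=0$ we obtain $-E\le C\gamma\Lambda+w_B$, and so $z|B|\le C\gamma\Lambda$. Consequently
$$\|\Phi W_s^{-1/2}\|\le C\gamma\Lambda/z,\qquad\Lambda+K=(1+O(\gamma))(\Lambda+H_\Lambda+T). \tag{21}$$
The bound $M_B(\Lambda)\le Cz^2$ follows from Eqs. (19) and (21).

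Let $\xi$ be a unit vector in the spectral subspace $K\le\gamma^3\Lambda$; this includes $\Omega$. On the range of $P^\perp$ we have $K\ge\Lambda W/4$. Eqs. (19) and (21) also give
$$\|W^{-1/2}P^\perp KP\xi\|\le C\gamma^2\Lambda.$$
Expanding $\langle P^\perp\xi,K\xi\rangle$ into its two blocks yields $\|W^{1/2}P^\perp\xi\|\le C\gamma^2$. Hence, for each component,
$$\langle\xi,\sigma\Omega\rangle=z\langle\xi,\tilde\sigma\Omega\rangle+O(\gamma^3z),\qquad\langle\tilde\sigma\Omega,\sigma\Omega\rangle=z+O(\gamma^3z). \tag{22}$$
Taking $\xi=\Omega$ finishes the proof of (a).

Let $\hat\nu$ be the spectral measure of $K$ in $\tilde\sigma^\alpha\Omega$, averaged over $\alpha$. Its mass is at most 1. We have
$$K\tilde\sigma\Omega=(\sigma\cdot\Phi)\tilde\sigma\Omega-\tilde\sigma(\sigma\cdot\Phi)\Omega.$$
The first term has norm at most $C\gamma\Lambda$ after multiplication by $W^{-1/4}$. So does the second after multiplication by $W_s^{-1/4}$. By Eq. (21),
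$$\int\frac{\omega^2\,d\hat\nu}{\sqrt{1+\omega/\Lambda}}\le C\gamma^2\Lambda^2. \tag{23}$$
In particular, $\int\omega\,d\hat\nu\le C\gamma\Lambda$.

For (b), use the inequality $\langle v,A^{-1}v\rangle\ge2\,\mathrm{Re}\langle\xi,v\rangle-\langle\xi,A\xi\rangle$. Take $A=1+\gamma^2K/\Lambda$, $v=\sigma\Omega$ and $\xi=z\tilde\sigma\Omega$, and apply Eq. (22).

For (c), the Pauli algebra gives
$$3\int\omega\,d\hat\nu=4\langle P\Omega,(T-E)P\Omega\rangle-\langle P\Omega,KP\Omega\rangle.$$
Here $\langle P\Omega,KP\Omega\rangle=-\langle P\Omega,KP^\perp\Omega\rangle=O(\gamma^4\Lambda)$. If $\Lambda$ is not weak, then $-E\ge\gamma^2\Lambda$, and so $\int\omega\,d\hat\nu\ge\gamma^2\Lambda$.

By Eq. (23), frequencies above a large absolute multiple of $\Lambda$ contribute at most a quarter of $\gamma^2\Lambda$. The same is true of frequencies below $\gamma^3\Lambda$. Thus $\hat\nu$ has mass at least $c\gamma^2$ above $\gamma^3\Lambda$. Eq. (22) transfers this loss of low-frequency weight to $\nu_B$. ∎

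### D. Self-consistency

Let $\Lambda$ be accessible. For any $B$ and any $\lambda\ge\Lambda$, apply Lemma 6(a) at the first scale above $\max(\lambda,w_B/\gamma)$. By Eq. (20),
$$M_B(\lambda)\le Cz^2\big[\max(\lambda,w_B/\gamma)/\Lambda\big]^{1/2}.$$
We have $\mathbb Ew_B\le\gamma^4\Lambda$, so $M(\lambda)\le Cz^2(\lambda/\Lambda)^{1/2}$. The event $w_B>\gamma\Lambda$ has probability at most $\gamma^3$ and contributes at most $C\gamma^3z^2$ to $M(\Lambda)$.

Now average Lemma 6(b) and put $L=\gamma^{-10}$. Frequencies above $L\Lambda$ contribute at most $C\gamma^{-2}L^{-1/2}z^2$ to the integral. Therefore
$$M(L\Lambda)\ge M_+\equiv(1-C\gamma^3)z^2. \tag{24}$$

Below, "poly" denotes a polynomial in $p$ whose degree and coefficients depend only on $\gamma$. Eq. (4) gives $\mu((0,pL\Lambda])\ge M(L\Lambda)^{p-1}-q^{p-1}$. The first scale $\Lambda'$ above $pL\Lambda$ is weak, so
$$\mu((0,\Lambda'])\le\Lambda'b(\Lambda')\le\gamma^2\Lambda'^2/z(\Lambda')^2.$$
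With Eq. (20), this implies
$$M_+^{p-1}\le q^{p-1}+\mathrm{poly}\cdot\Lambda^2/z^2. \tag{25}$$

*Every accessible scale is weak.* Suppose that $\Lambda$ is not weak. Averaging Lemma 6(c) gives
$$q\le M(\gamma^3\Lambda)\le M_-\equiv(1-c\gamma^2)z^2.$$
The ratio $M_-/M_+$ is less than 1 and independent of $p$. For large $p$, Eq. (25) becomes $z^2M_+^{p-1}\le\mathrm{poly}\cdot\Lambda^2$.

By Eq. (18), $b(\gamma^3\Lambda)\le\mathrm{poly}\cdot M_-^{(p-2)/2}$. Next, if $p-1$ frequencies sum to at most $\Lambda$, then at most $\gamma^{-3}$ of them exceed $\gamma^3\Lambda$. Since $M(\Lambda)\le CM_-$, Eq. (4) gives $\mu((0,\Lambda])\le\mathrm{poly}\cdot M_-^{p-1}$. Combining these estimates,
$$z^2b(\Lambda)\le z^2b(\gamma^3\Lambda)+\frac{z^2\mu((0,\Lambda])}{\gamma^3\Lambda}\le\mathrm{poly}\cdot\Big(\frac{M_-}{M_+}\Big)^{(p-2)/2}\Lambda.$$
For large $p$ this is less than $\gamma^2\Lambda$, a contradiction. By induction, every scale $\Lambda\ge\gamma^{-4}w$ is accessible and weak.

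*Proof of Eq. (9).* At all these scales, Eq. (25) gives $z(\Lambda)\le(1+\gamma)\max(\sqrt q,\Lambda^{1/p})$ for large $p$. Apply Lemma 6(a) at the first scale above $\max(\gamma^{-4}w,w_B/\gamma)$ and average:
$$\mathbb E|m|^p\le(1+\gamma)^{2p}\Big(q^{p/2}+\frac{2w}{r\gamma^4}\Big).$$
Eq. (9) follows on taking $\gamma$ small and then $p$ large.

*Proof of Eq. (10).* Fix $\gamma$ as an absolute constant. Since $\mu((0,\Lambda])\le p(Cz^2)^{p-1}$, the shell coupling satisfies $\varepsilon^2\le p(Cz^2)^p/\Lambda^2$.

If the ratio $z/\Lambda^{1/p}$ is below a small absolute constant, then $\varepsilon\le2^{-p}$ and the ratio increases at the next step. In any step it falls by at most a factor of 2. It is at least $1/4$ at the first scale above $p$. Hence $z(\Lambda)\ge c\Lambda^{1/p}$ for $\gamma^{-4}w\le\Lambda\le p$.

Finally, use Eq. (24) at the first scale above $\gamma^{-4}w$, together with $M(L\Lambda)\le q+L\Lambda X$. ∎

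## V. Conclusion

At large fixed $p$, the quantum $p$-spin model separates two notions that are often identified. Its annealed free energy fails at $\beta=(3-o(1))^p$, yet its overlap vanishes at every temperature. The divergence found in Ref. [5] thus forces neither replica symmetry breaking nor a non-diagonal overlap. The ground state also responds to fields with the SYK exponent, although the model contains no fermions and no external field.

Several questions remain open. Our $p_0$ is large and we have not estimated it, so the conjectured threshold $p=5$ [6] is not settled. The theorems concern equilibrium order and do not exclude a purely dynamical transition. We have also not derived the conformal form of the zero-field correlator, or a Schwarzian description.

## Appendix: Deriving the single-spin equations

Here we prove Proposition 3. In steps 1 and 2, $\beta$ and $d$ are fixed and constants may depend on them. We pass to subsequences as needed.

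### 1. Locality

Evolve operators with $H_d+\sum_iv_i\cdot\sigma_i$. Let $C_{ij}(t)$ be the largest norm of a commutator between $\sigma_i^\alpha(t)$ and a unit-norm operator on site $j$.

For $j\ne i$, this commutator vanishes if all terms touching $j$ are deleted. Restore those terms by Duhamel's formula, and iterate. This gives the self-avoiding Lieb-Robinson bound (cf. [21])
$$C_{ij}(t)\le2\sum_kn_{ij}(k)\frac{(2|t|/\sqrt d)^k}{k!}.$$
Here $n_{ij}(k)$ counts paths from $j$ to $i$ through $k$ distinct terms and distinct sites.

The sum $\sum_in_{ij}(k)$ has mean at most $(dp^2)^k$, and bounded second moment for each $k$. Hence $\Gamma_j=\sum_i\sup_{|t|\le t_0}C_{ij}(t)$ is uniformly integrable for each $t_0$. Since $\Gamma_j\le2N$, it follows that $\mathbb E\Gamma_j^2=o(N)$.

Define
$$\mathbf G(t)=\frac1{3N}\sum_{i,\alpha}\sigma_i^\alpha(t)\sigma_i^\alpha.$$
The bound has three consequences:

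- Operators on independently chosen random sites asymptotically commute in norm, at all real times.
- For each $k$, the average of $\sigma_I(t)\sigma_I$ over strings of weight $k$ is $\mathbf G(t)^k+o(1)$ in norm.
- Changing one term or one field changes $N\mathbf G(t)$ by an amount controlled by the $\Gamma_j$ of the sites involved.

### 2. Concentration of $\mathbf G$

We use the standard device of a generic perturbation [22]; Ref. [4] uses a related one for SYK. Let $A_k$ run over the real and imaginary parts of $N\mathbf G(t)$ at finitely many times. Add $\varepsilon_N\sum_kx_kA_k$ to the Hamiltonian, with $x_k\in[0,1]$, and call the result $\tilde H$.

The Poincaré inequalities for Poisson and Gaussian variables give $\mathrm{Var}\ln Z\le CN(1+\mathbb E\Gamma_j^2)=o(N^2)$. Choose $\varepsilon_N\to0$ so slowly that $\varepsilon_NN\to\infty$ and $\sqrt{\mathrm{Var}\ln Z}=o(\varepsilon_NN)$.

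Since $\ln Z$ is convex in $x_k$, two facts hold on average over $x_k$. First, $\langle A_k\rangle/N$ concentrates over the disorder. Second, the Duhamel variance $(A_k;A_k)$ is $o(N^2)$, as one sees by integrating $\partial_{x_k}^2\ln Z$.

Splitting the spectral representation at frequency $L$ gives
$$\langle A_k^2\rangle-\langle A_k\rangle^2\le(1+\beta L/2)(A_k;A_k)+\|[\tilde H,A_k]\|^2/L^2.$$
By step 1, the commutator is $O(N)$ in probability. The thermal variance is therefore $o(N^2)$ as well.

Fix suitable $x_k$, and enlarge the set of times to a dense set by a diagonal argument. Then $\mathbf G(t)$ concentrates on a deterministic function $\int e^{-i\omega t}d\nu_\beta$. By step 1, the perturbation has vanishing effect on local real-time dynamics. Its variation under a change of one term or field also vanishes.

### 3. Sum rules

Now let $d\to\infty$. Write $G(\tau)=\int e^{-\omega\tau}d\nu_\beta$, and let $\bar R_k$ be the limit of $\mathbb ER_k$. Put $q_\beta=\bar R_1$.

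The measures $\nu_\beta$ are tight, uniformly in $d$ and in $\beta\ge1$. Indeed, their first moment is $-\frac43\mathbb E\langle\sigma\cdot(\phi+v)\rangle$, where $\sigma\cdot\phi$ is the sum of the terms touching a random site. This is bounded because $\mathbb E\|H_d\|=O(N)$ [15]. Detailed balance controls the negative frequencies.

By steps 1 and 2, strings of weight $k$ have spectral measure $\nu_\beta^{*k}$. Their imaginary-time correlator is thus $G(\tau)^k$, and $\bar R_k\le G(\tau)^k$ for every $k$. The limiting law of $Q$ is therefore supported in $|Q|\le G(\tau)$, which gives
$$0\le G(\tau)^p-\bar R_p\le pG(\tau)^{p-1}\big[G(\tau)-q_\beta\big]. \tag{A1}$$

Gaussian integration by parts in $\zeta$ yields
$$\chi\equiv\int_0^\beta(G-q_\beta)\,d\tau=-\frac{\mathbb E[\zeta\cdot m]}{3s}\le\frac{\sqrt{q_\beta}}s. \tag{A2}$$
For the couplings, use the Poisson add-one-term formula and expand in $d^{-1/2}$:
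$$-\mathbb E\langle\sigma\cdot\phi\rangle=p\int_0^\beta(G^p-\bar R_p)\,d\tau. \tag{A3}$$

### 4. The cavity field

Choose a site uniformly and write $\tilde H=H'+\sigma\cdot(\phi+v)+o(1)$, where $H'$ involves only the other sites. Each $\phi^\alpha$ is $d^{-1/2}$ times a sum of $\mathrm{Poisson}(dp/3)$ signed uniform strings of weight $p-1$. These strings are independent of $H'$.

Let $\rho'$ be the Gibbs state of $H'$, with the chosen spin maximally mixed. At fixed $d$, the relative entropies between $\rho$ and $\rho'$ are bounded in probability. A projector whose probability vanishes in one state therefore has vanishing probability in the other. So $\mathbf G(t)$ concentrates on the same function in $\rho'$.

Evolve $\phi(t)$ with $H'$, and compute its moments in $\omega'=\mathbb E\,\mathrm{Tr}(\rho'\,\cdot\,)$. Distinct strings commute as $N\to\infty$. Only pairings survive as $d\to\infty$. Thus $\omega'$ becomes a Gaussian thermal state with covariance $D=\frac p3G^{p-1}$ in each component.

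Write $\phi=\phi_0+\tilde\phi$. The classical Gaussian vector $\phi_0$ comes from the zero-frequency atom of $D$, which is at least $\frac p3q_\beta^{p-1}$. The field $\tilde\phi$ has the remaining covariance $\tilde D$ and is in a factor state [23].

The true Gibbs state is $\rho=Y\rho'Y^\dagger/\mathcal Z$ up to $o(1)$. Here $Y$ is the Dyson series in $\sigma\cdot(\phi+v)$ over an imaginary time $\beta/2$. The normalization obeys $\mathcal Z\ge1$ by the Peierls-Bogoliubov inequality.

For $0\le f\le1$, consider the functional
$$\omega''=\mathbb E\big[f(v)\,\mathcal Z^{-1}\mathrm{Tr}(\rho'\,\cdot\,)\big].$$
It satisfies the KMS condition for the cavity dynamics, and $0\le\omega''\le\omega'$. Both properties pass to the limit. A KMS functional dominated by a KMS state has a density in the center of that state's von Neumann algebra [24, Sec. 5.3]. Here the center consists of the functions of $\phi_0$. So the quenched normalization can change only the joint law of $(v,\phi_0)$.

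The limit may be taken term by term in the Dyson series. Imaginary-time moments converge by KMS analyticity. By Hölder's inequality for traces, their mean squares are bounded by moments of a scalar Poisson sum of signs. The generating function of that sum is bounded uniformly in $d$. For this step we restrict to bounded $v$, and then remove the restriction by tightness.

We conclude that the chosen spin is described by a mixture, over $B_0=v+\phi_0$, of thermal states of a spin coupled to the field $B_0$ and the Gaussian bath $\tilde D$.

### 5. The limit $\beta\to\infty$

Eq. (A2) gives $\int_0^\beta\tilde D\,d\tau\le p^2\chi\le p^2/s$. In Wick's theorem for the single-spin state, a factor $\tilde\phi(t)$ contracts either with another such factor or with the interaction. The two cases contribute at most $p/3$ and $\int_0^\beta\tilde D\,d\tau$ respectively. The $k$th moments are therefore bounded by $C_{p,s}^k\sqrt{k!}$, uniformly in $\beta$ and $B_0$.

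Convexity of $\ln Z$ in the coupling gives
$$-\langle\sigma\cdot(\tilde\phi+B_0)\rangle\ge\max\big(0,\,|B_0|-\beta^{-1}\ln2\big).$$
Hence $B_0$ is tight. We may pass to a limit in law of $v$, $B_0$ and all real-time correlators. The moment bounds make the real-time Dyson series converge uniformly, and detailed balance removes the negative frequencies.

The GNS construction then gives $K\ge0$ and $K\Omega=0$. The commutators of $\tilde\phi$ are those of the measure $\mu$ in Eq. (4), and $b(\infty)\le p^2/s$.

The operator $K_0=K-\sigma\cdot(\tilde\phi+B_0)$ commutes with $\sigma$ and evolves $\tilde\phi$ freely. It is the average of $K$ over conjugation by the four Paulis, so $K_0\ge0$. An annihilation operator for frequencies above $\Lambda$ lowers $K_0$ by at least $\Lambda$. Those modes are therefore in a multiple of the Fock representation.

After the modes in $(0,\infty)$ are subtracted from $\tilde\phi$, the remainder is static and commutes with all observables. Decompose over its values and add it to $B_0$. This defines $B$ and gives a self-consistent solution.

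It remains to check Eqs. (7) and (8). For $\tau\le\beta/2$, monotonicity gives $0\le G(\tau)-q_\beta\le\chi/2\tau$. Hence $q_\beta\to q$ and, by Eq. (A1), $\bar R_p\to q^p$. Fatou's lemma in Eq. (A2) gives
$$2X=2\int_0^\infty(G-q)\,d\tau\le\sqrt q/s,$$
which proves Eq. (7).

The field $v$ is bounded in $L^{p'}$, so it is uniformly integrable. Thus $\mathcal E=-\mathbb E[v\cdot m]$ in the limiting model. Hölder's inequality gives the first half of Eq. (8).

For the second half, use the pull-through formula
$$a^\alpha(1)\Omega=-\int d\mu(\omega)\,(K+\omega)^{-1}\sigma^\alpha\Omega.$$
It shows that the modes in $(0,\infty)$ contribute $2p\int_0^\infty(G^{p-1}-q^{p-1})G\,d\tau$ to $-\mathbb E\langle\sigma\cdot(\phi+B)\rangle$. The static field contributes $\mathbb Ew_B$. At every stage, minus the interaction energy is nonnegative up to $o(1)$, so Fatou's lemma bounds the sum of these two contributions by $\mathcal E$ plus the limit of Eq. (A3).

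In Eq. (A3), bound the integral over $[L,\beta-L]$ by Eqs. (A1) and (A2). Let $\beta\to\infty$ and then $L\to\infty$. The limit is at most
$$2p\int_0^\infty(G^p-q^p)\,d\tau+p^2q^{p-1/2}/s.$$
Subtracting the contribution of the modes, we obtain
$$\mathbb Ew_B\le\mathcal E+2pq^{p-1}X+p^2q^{p-1/2}/s\le\mathcal E+2p^2q^{p-1/2}/s.\qquad∎$$
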